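\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\benu}{\begin{enumerate}\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}}
\newcommand{\eenu}{\end{enumerate}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fE}{\mathfrak{E}}
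\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Topological graph algebras and the sphere spectrum]
{Purely infinite topological graph algebras and the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which separable, nuclear, stable, $\cO_\infty$-stable $C^*$-algebras, with arbitrary primitive ideal space, come from finite-dimensional topological graphs. They are those whose ideals satisfy the UCT and whose ideal-related $K$-theory is induced from a bounded cosheaf of spectra. In two broad cases we also characterize the algebras of all topological graphs and of all principal \'etale groupoids. For a family of algebras with one non-trivial ideal, the answer is given by the denominators of Bernoulli numbers.
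\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

In \cite{K1}, T. Katsura attached a $C^*$-algebra $\cO(E)$ to each topological graph $E$. In \cite{K2}, he realized many known algebras in this way, and pointed out that he had no example of a nuclear $C^*$-algebra which satisfies the Universal Coefficient Theorem (UCT) and lies outside his class. In \cite{K4}, he showed that the class contains all UCT Kirchberg algebras. Recently, principal groupoid models have been found for these algebras by S. Evington and P. Sibbel \cite{ES1,ES2}, and for the stably finite classifiable algebras by N. A. Ivanov and A. I. Raad \cite{IR}. Without simplicity the UCT cannot be sufficient, because groupoid $C^*$-algebras are isomorphic to their opposites and continuous trace algebras need not be (see \cite{BS,DHP}). So the problem is to describe the class.

We consider this problem for the algebras in Kirchberg's non-simple classification theorem, with no restriction on the primitive ideal space $X$. The $K$-theory of the ideals of such an algebra $A$ forms a cosheaf on $X$ of modules over the $K$-theory spectrum $KU$. The deciding question turns out to be whether this cosheaf is defined over the sphere spectrum, that is, whether it has the form $KU\wedge F$. We prove that $A$ comes from a finite-dimensional topological graph if and only if its ideals satisfy the UCT and a bounded $F$ exists. This happens exactly when $A$ is equivalent to a commutative algebra with finite-dimensional spectrum in $E$-theory over $X$ (Theorem \ref{MainA}). When $X$ is a point, $F$ always exists, and we recover the stable case of \cite{K4}.

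Suppose that $A$ has finitely many ideals, all with finitely generated $K$-theory, or that all its ideals have torsion $K$-theory. Then no bounds are needed, and the same condition also decides whether $A$ comes from a principal \'etale groupoid (Theorem \ref{MainB}). The condition is restrictive as soon as there is one non-trivial ideal. For odd $n\geq3$ and even $k\geq 2$ we give such an algebra, isomorphic to its opposite, which is a topological graph algebra exactly when $n$ divides the denominator of $B_k/2k$ (Theorem \ref{MainC}).

In Section \ref{SecPre}, we collect definitions and known results. Section \ref{SecLax} contains the topological construction on which the paper rests. In Section \ref{SecGraph}, we use it to turn any commutative algebra over $X$ into a topological graph. In Sections \ref{SecBack} and \ref{SecCosheaf}, we obtain commutative algebras from graphs and from cosheaves. In Section \ref{SecGroupoid}, we obtain cosheaves from groupoids. Section \ref{SecMain} puts these steps together, and the last two sections treat examples.

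\section{Preliminaries}\label{SecPre}

A topological graph $E=(E^0,E^1,d,r)$ has locally compact Hausdorff spaces $E^0,E^1$, a local homeomorphism $d\colon E^1\to E^0$ and a continuous map $r\colon E^1\to E^0$. We follow \cite[Section 1]{K2} for the module $C_d(E^1)$, the algebras $\cT(E)$ and $\cO(E)$, their generators $(t^0,t^1)$, and regular vertices. A loop is a path of positive length whose domain equals its range. We call $E$ {\em finite-dimensional} if $E^0$ has finite covering dimension. All groupoids are second countable, locally compact, Hausdorff and \'etale.

\begin{definition}
A non-zero $C^*$-algebra $A$ is {\em of Kirchberg type} if it is separable and nuclear and $A\cong A\otimes\cO_\infty\otimes\K$.
\end{definition}

Throughout, $X$ is the primitive ideal space of such an algebra. We use three properties of $X$. It has a countable base $U_1,U_2,\ldots$, which we fix. Every point has a base of compact neighborhoods. Finally $X$ is sober: if a filter of open sets contains a union only when it contains one of its members, then it is the neighborhood filter of a unique point. For open sets we write $O\ll U$ if some compact set lies between $O$ and $U$. In this case $O\ll O'\ll U$ for some open $O'$.

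\begin{lemma}\label{point}
Let $O_1\gg O_2\gg\cdots$ be open sets with points $x_n\in O_n$. Suppose that for each $j$ and all large $n$, $x_n\in U_j$ implies $O_n\subset U_j$. Then $\{O_n\}$ is a neighborhood base of a unique point of $X$.
\end{lemma}

\begin{proof}
Suppose that $O_n\subset\bigcup_iV_i$ with $V_i$ open. Then $O_{n+1}$ is covered by finitely many $U_j$, each contained in some $V_i$. For large $k$, one of them contains $x_k$, and hence $O_k$. Now use sobriety.
\end{proof}

\begin{definition}
A {\em space over $X$} is a second countable locally compact Hausdorff space $W$ with a continuous map $\tau\colon W\to X$. We put $W_U=\tau^{-1}(U)$. A continuous map $\rho\colon W'\to W$ is {\em lax} if $\rho^{-1}(W_U)\subset W'_U$ for all open $U$, that is, if every neighborhood of $\tau(\rho(w))$ contains $\tau(w)$.
\end{definition}

A $C^*$-algebra over $X$ is a $C^*$-algebra $A$ with a continuous map $\Prim A\to X$. It has an ideal $A(U)$ for each open $U\subset X$. In \cite{DM}, M. Dadarlat and R. Meyer constructed the $E$-theory category $\fE(X)$ of separable $C^*$-algebras over $X$. It is triangulated, and is the target of the universal half-exact, stable homotopy functor. Let $\cL_m$ be the finite topology generated by $U_1,\ldots,U_m$, let $X_m$ be the corresponding finite $T_0$ quotient of $X$, and put $\cL=\bigcup_m\cL_m$.

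\begin{proposition}[{\cite{DM}}]\label{DM}
Let $A,B$ be separable $C^*$-algebras over $X$.
\benu
\item The map $\fE(X;A,B)\to\varprojlim\fE(X_m;A,B)$ is surjective.
\item An element of $\fE(X;A,B)$ is invertible if it gives an $E$-equivalence from $A(U)$ to $B(U)$ for every open $U$.
\item If every $A(U)$ is nuclear and satisfies the UCT, then $A$ lies in the localizing subcategory of $\fE(X_m)$ generated by the copies of $\C$ over the points of $X_m$.
\eenu
\end{proposition}

The next result is E. Kirchberg's classification theorem, in the form obtained by J. Gabe.

\begin{theorem}[{\cite{G1,G2}}]\label{class}
Two algebras of Kirchberg type with primitive ideal space $X$ are isomorphic if they are $\fE(X)$-equivalent.
\end{theorem}

Diagrams and colimits of spectra are taken in the $\infty$-categorical sense. We write $S$ for the sphere spectrum and $S/n$ for the Moore spectrum of $\Z/n$. A {\em cosheaf} is a covariant functor $F$ on open sets such that $F(\emptyset)=0$, $F(U\cup V)$ is the pushout of $F(U)\leftarrow F(U\cap V)\to F(V)$, and directed unions go to colimits. It follows that $F(U)$ is the colimit of $F$ over any open cover of $U$ which is closed under taking open subsets.

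Operator $K$-theory is a functor $\bK$ with values in $KU$-modules. It is homotopy invariant, stable and continuous, and sends extensions to fiber sequences (see \cite{BEL}). Thus a $C^*$-algebra $A$ over $X$ gives a cosheaf $\bK_A(U)=\bK(A(U))$.

\begin{definition}
A {\em spherical model} of $A$ is a cosheaf of spectra $F$ on $X$ such that $KU\wedge F\simeq\bK_A$ as cosheaves of $KU$-modules. A cosheaf $F$ is {\em bounded} if there is $c\in\N$ such that, for every open $U$,
$$\pi_iF(U)=0\ \ (i<-c),\qquad H_i(F(U);\Z)=0\ \ (i>c).$$
\end{definition}

For a second countable locally compact Hausdorff space $V$, let $\Pi(V)$ be the stable cohomotopy spectrum of the one-point compactification $\widetilde V$, formed from the spaces of pointed maps $\widetilde V\to S^n$. We use the following standard facts. As a functor of $C_0(V)$, $\Pi$ is homotopy invariant, exact and continuous. On finite complexes it is the Spanier--Whitehead dual. Since $\widetilde V$ is a projective limit of finite complexes of dimension at most $\dim\widetilde V$, we have a natural equivalence
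$$KU\wedge\Pi(V)\simeq\bK(C_0(V)),$$
and $H_i(\Pi(V);\Z)=0$ for $i>0$, and $\pi_i\Pi(V)=0$ for $i<-\dim\widetilde V$. So for a space $W$ over $X$, the cosheaf $\Pi_W(U)=\Pi(W_U)$ is a spherical model of $C_0(W)$. It is bounded if $\dim W<\infty$.

\section{Spaces with many lax maps}\label{SecLax}

In this section, we embed a given space over $X$ into one in which every open set receives many lax maps. These maps will be the edges of a graph. Until Proposition \ref{P}, we assume that $X$ is compact and that $W$ is a non-empty compact metric space over $X$.

\begin{definition}
A {\em letter} $a$ consists of open sets $O_a(t)\subset X$ for dyadic $t\in[0,1]$ with $O_a(t)\ll O_a(s)$ for $s<t$, a point $x_a\in O_a(1)$, and a closed set $C_a\subset W$ with $\tau(C_a)\subset O_a(1)$. If $C_a\neq\emptyset$, we also require a point $w_a\in C_a$ with $\tau(w_a)=x_a$. We write $\supp a=O_a(0)$ and $\core a=O_a(1)$.
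\end{definition}

We will choose finite sets $\Lambda_1,\Lambda_2,\ldots$ of letters, regarded as disjoint. We call $|a|=m$ the {\em level} of $a\in\Lambda_m$. We start with $\Lambda_1=\{o\}$, where $O_o(t)=X$ and $C_o=W$. Given $\Lambda_1,\ldots,\Lambda_m$, put
$$\cF_m=\{U_1,\ldots,U_m\}\cup\{O_a(j2^{-m})\mid |a|\leq m,\ 0\leq j\leq2^m\}.$$

\begin{lemma}\label{letters}
We can choose the sets $\Lambda_{m+1}$ so that the following hold.
\benu
\item If $b\in\Lambda_{m+1}$ and $x_b\in U\in\cF_m$, then $\supp b\subset U$.
\item If $U'\ll U$ are in $\cF_m$, then $U'$ is covered by the cores of those $b\in\Lambda_{m+1}$ with $\supp b\subset U$.
\item The sets $C_b$ for $b\in\Lambda_{m+1}$ have diameter at most $1/m$, and their interiors cover $W$. Each is contained in $C_{b^\flat}$ for a chosen $b^\flat\in\Lambda_m$.
\item If $b\in\Lambda_{m+1}$, $|a|\leq m$ and $C_a\cap C_b\neq\emptyset$, then $\supp b\subset\core a$.
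\eenu
\end{lemma}

\begin{proof}
For $x\in X$, let $O_x(0)$ be the intersection of the members of $\cF_m$ containing $x$. By interpolation, extend it to a family $O_x(t)$ with $x\in O_x(1)$. All new letters have the form $(O_x,x,C)$, so (i) holds. By compactness, finitely many of them with $C=\emptyset$ give (ii).

Choose $0<\delta\leq1/(2m)$ so small that each closed $\delta$-ball lies in some $C_a$ with $|a|=m$, and that $\dist(w,C_a)\leq\delta$ implies $\tau(w)\in\core a$ whenever $|a|\leq m$. Each $w\in W$ has a closed neighborhood $C$ in its $\delta$-ball with $\tau(C)\subset O_{\tau(w)}(1)$. Finitely many of the letters $(O_{\tau(w)},\tau(w),C)$, with marked point $w$, give (iii). In the situation of (iv) we have $x_b\in\core a\in\cF_m$, so (i) applies.
\end{proof}

Let $\Omega$ be the disjoint union of $W$ and all the $\Lambda_m$. We make letters isolated. A basic neighborhood of $w\in W$ consists of the open $\e$-ball and the letters $b$ with $C_b\neq\emptyset$, $|b|>1/\e$ and $\dist(w_b,w)<\e$. Then $W\cup\{b\mid C_b\neq\emptyset\}$ is compact and metrizable, of dimension $\dim W$. By Lemma \ref{letters} (i),
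\begin{equation}\label{conv}
\text{if $b\to w$, then $\supp b$ is eventually inside each neighborhood of $\tau(w)$.}
\end{equation}

A letter $a$ has three kinds of {\em successors} in $\Omega$, each with a {\em weight}.
\begin{itemize}
\item A {\em step} is a letter $b$ with $|b|=|a|+1$ and $\supp b\subset O_a(t)$ for some $t>0$. Its weight is the supremum of these $t$.
\item A {\em jump} is a letter $b$ with $|b|\geq|a|+2$ and $C_a\cap C_b\neq\emptyset$. Its weight is $1$.
\item A {\em stop} is a point of $C_a$. Its weight is $1$.
\end{itemize}
The successors of $a$ form a compact subset of $\Omega$. For a step or a jump $b$ we have $\supp b\ll\supp a$, using Lemma \ref{letters} (iv) for jumps.

A {\em chain} is a sequence in which each term is a successor of the previous one, and which is infinite or ends with a stop. Let $T_a$ be the set of chains starting at $a$. For a chain $p$, let $p(j)$ be its first term which is a stop or has level at least $j$. We topologize $T_a$ by the injection $p\mapsto(p(j))_j\in\prod_j\Omega$.

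Note that $p(j+1)=p(j)$ unless $p(j)\in\Lambda_j$, in which case $p(j+1)$ is an arbitrary successor of $p(j)$. By induction, the space of truncations $(p(1),\ldots,p(j))$ is a finite disjoint union of compact subsets of $\Omega$. Their projective limit $T_a$ is therefore compact and metrizable, and $\dim T_a\leq\dim W$. A basic neighborhood of an infinite chain is given by fixing an initial segment. A basic neighborhood of $(a_1,\ldots,a_k,w)$ consists of the chains which begin with $a_1,\ldots,a_k$ and whose next term is near $w$ in $\Omega$.

Let $h(p)$ be the infimum of the weights along $p$. The function $h$ is upper semicontinuous. If $p$ ends with $w$, put $\tau(p)=\tau(w)$. If $p$ is infinite, the supports of its letters form a neighborhood base of a point $\tau(p)$, by Lemmas \ref{point} and \ref{letters} (i). In both cases $\tau(p)$ lies in the support of each letter of $p$. Together with \eqref{conv}, this shows that $\tau\colon T_a\to X$ is continuous.

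\begin{lemma}\label{step}
If $x\in\core a$, then $a$ has a step $a'$ of weight at least $1-2^{-|a|}$ with $x\in\core a'$. If $|b|\geq|a|+2$ and $\supp b\subset\core a$, then $a$ has a step $a'$ of weight at least $1-2^{-|a|}$ with $\supp b\subset\core a'$.
\end{lemma}

\begin{proof}
For the first claim, apply Lemma \ref{letters} (ii) to $O_a(1)\ll O_a(1-2^{-|a|})$. For the second, take $x=x_b$ and use Lemma \ref{letters} (i).
\end{proof}

The next lemma raises the weights of all chains at once, in a continuous way.

\begin{lemma}\label{raise}
If $|b|>|a|$ and $\supp b\subset\core a$, then there is a lax map $\rho\colon T_b\to T_a$ with $h\circ\rho\geq1-2^{-|a|}$.
\end{lemma}

\begin{proof}
Say that $c'$ {\em guards} $c$ if $|c'|=|c|-1$ and $\supp c\subset\core c'$. Then $c$ is a step from $c'$ of weight $1$. By Lemma \ref{step}, there is a sequence of steps, possibly of length zero, from $a$ to a guard of $b$. Every $\rho(p)$ begins with this sequence.

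We now read $p$ term by term and write $\rho(p)$. When we have just read a letter $c$, the last letter written will be a guard $c'$ of $c$. There are three possibilities for the next term of $p$.
\begin{itemize}
\item It is a step $e$. Then $\supp e\subset\core c'$ and $|e|=|c'|+2$. Lemma \ref{step} gives a step $e'$ from $c'$ which guards $e$. We choose $e'$ depending only on $(c',e)$, and write it.
\item It is a jump $e$. We write $c,e^\flat$. The set $C_{e^\flat}$ contains $C_e$, so it meets $C_c$. By Lemma \ref{letters} (iv), $e^\flat$ is a successor of $c$ of weight $1$, and it guards $e$.
\item It is a stop $w$. We write $c,w$.
\end{itemize}
All weights of $\rho(p)$ are at least $1-2^{-|a|}$. The map $\rho$ is clearly continuous at infinite chains. It is continuous at finite chains because $e\to w$ implies $e^\flat\to w$.

If $p$ is finite, then $\tau(\rho(p))=\tau(p)$. If $p$ is infinite, then $\rho(p)$ contains infinitely many guards of letters of $p$. Their supports contain $\tau(p)$ and form a neighborhood base of $\tau(\rho(p))$. Thus $\rho$ is lax.
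\end{proof}

\begin{lemma}\label{germ}
If $q\in T_o$ and $\tau(q)\in\core a$, then there is a lax map $\rho$ from an open neighborhood of $q$ to $T_a$ with $h\circ\rho\geq1-2^{-|a|}$.
\end{lemma}

\begin{proof}
If $q$ is infinite, it has a letter $b$ with $|b|>|a|$ and $\supp b\subset\core a$. For chains near $q$, delete the terms before $b$. If $q=(a_1,\ldots,a_k,w)$, then Lemma \ref{letters} (iii) and \eqref{conv} give such a letter $b$ with $w$ in the interior of $C_b$. All elements of $\Omega$ near $w$ are successors of $b$. For chains near $q$, replace $a_1,\ldots,a_k$ by $b$. In both cases we get a continuous map to $T_b$ preserving $\tau$. Compose it with the map in Lemma \ref{raise}.
\end{proof}

We now drop the compactness assumptions.

\begin{proposition}\label{P}
Every space $W$ over $X$ is a closed subspace of a space $P$ over $X$ with the following properties.
\benu
\item The map $U\mapsto P_U$ is injective.
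\item For each $y\in P$ and each neighborhood $V$ of $y$, there is an open set $U\ni\tau(y)$ such that every point of $P_U$ has an open neighborhood with a lax map into $V$.
\eenu
If $\dim W<\infty$, then $\dim P<\infty$.
\end{proposition}

\begin{proof}
Add to $X$ a point $\infty$ whose only neighborhood is the whole space. The result is compact and has the three properties listed in Section \ref{SecPre}. The space $\widetilde W$ lies over it, with $\tau(\infty)=\infty$. If $P$ works for $\widetilde W$, then its open subset $P_X$ works for $W$. So we may assume that we are in the situation above. Put
$$P=\{(p,u)\in T_o\times(0,1]\mid u\leq h(p)\},\qquad\tau(p,u)=\tau(p).$$
This set is closed in $T_o\times(0,1]$. We embed $W$ by $w\mapsto((o,w),1)$.

(i) Let $U,U'$ be open and $x\in U\setminus U'$. By Lemma \ref{letters} (ii), there is a letter $b\neq o$ with $x\in\core b$ and $\supp b\subset U$. By Lemma \ref{step}, there is an infinite chain $p$ with $h(p)\geq1/2$ which goes from $o$ to $b$ and continues through letters whose cores contain $x$. Then $\tau(p)\in U$, and every neighborhood of $\tau(p)$ contains $x$. Hence $(p,1/2)\in P_U\setminus P_{U'}$.

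(ii) Let $y=(p,u)$ with $p=(a_1,a_2,\ldots)$. Choose $u'\in(0,u)$ and a neighborhood $V_0$ of $p$ with $(V_0\times\{u'\})\cap P\subset V$. We claim that there are $k$ and a letter $a$, which is a successor of $a_k$ of weight at least $u'$, such that $\tau(p)\in\core a$, $1-2^{-|a|}\geq u'$, and all chains beginning with $a_1,\ldots,a_k,a$ lie in $V_0$.

If $p=(a_1,\ldots,a_k,w)$, take $a$ of large level with $w\in C_a$. If $p$ is infinite, take $k$ large, put $m=|a_k|$, and choose $j$ with $u'\leq j2^{-m}<(j+1)2^{-m}<u$. Since $h(p)\geq u$, we have
$$\tau(p)\in\supp a_{k+1}\subset O_{a_k}((j+1)2^{-m})\ll O_{a_k}(j2^{-m}).$$
Now Lemma \ref{letters} (ii) gives $a\in\Lambda_{m+1}$ as claimed.

Put $U=\core a$. Near a point of $P_U$, take $\rho$ as in Lemma \ref{germ}. The map $(q,v)\mapsto((a_1,\ldots,a_k,\rho(q)),u')$ is lax and takes values in $V$.
\end{proof}

\section{Topological graphs from spaces over $X$}\label{SecGraph}

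In this section, we realize any space $W$ over $X$ by a topological graph. Toeplitz algebras of correspondences with infinite multiplicity were used to produce purely infinite algebras by A. Kumjian \cite{Ku}, and in the non-simple case by H. Harnisch and E. Kirchberg \cite{HK}. We follow this idea. Proposition \ref{P} is what allows the correspondence to come from a graph. Loops are removed by a minimal homeomorphism of an extra factor (cf.\ \cite{ES1}).

Let $P$ be given by Proposition \ref{P} for the space $W\times\R$. Put
$$Q=P\times[0,1)\times\T,\qquad E^0=Q\setminus\big((W\times\R)\times\{0\}\times\{1\}\big).$$
These are spaces over $X$ through $P$. By the Lindel\"of property, countably many lax maps $\rho_i\colon N_i\to P$, with $N_i\subset P$ open, suffice for Proposition \ref{P} (ii). We include $\id_P$ among them. Fix $\zeta\in\T$ of infinite order. Let $E^1$ be the disjoint union, over all $i$, all $s\in\Q\cap(0,1)$ and all $k\in\N$, of copies of $\{(y,t,z)\in E^0\mid y\in N_i\}$. On the copy $(i,s,k)$, put
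$$d(y,t,z)=(y,t,z),\qquad r(y,t,z)=(\rho_i(y),s,\zeta z).$$
This is a second countable topological graph $E$ without loops. Each edge is repeated infinitely often, so there are no regular vertices, and $\cO(E)=\cT(E)$. We identify $C_0(E^0)$ with its image under $t^0$.

\begin{lemma}\label{paths}
Let $V$ be a neighborhood of $v\in E^0$. There is an open set $U\ni\tau(v)$ such that every vertex of $E^0_U$ is the domain of a path of positive length with range in $V$.
\end{lemma}

\begin{proof}
The set $V$ contains some $V_1\times\{s\}\times I$, where $V_1$ is a neighborhood of the first coordinate of $v$, $s\in\Q\cap(0,1)$, and $I$ is an open arc. Take $U$ from Proposition \ref{P} (ii) for $V_1$. From any vertex of $E^0_U$, one edge leads into $V_1\times\{s\}\times\T$. The edges given by $\id_P$ and $s$ then rotate the last coordinate into $I$.
\end{proof}

\begin{lemma}\label{ideals}
We have $\Prim\cO(E)\cong X$, where $\cO(E)(U)$ is the ideal generated by $C_0(E^0_U)$. Moreover $\cO(E)$ is $\fE(X)$-equivalent to $C_0(W)$.
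\end{lemma}

\begin{proof}
Since $E$ has no loops, all ideals are gauge-invariant. Neither $E$ nor its restrictions to closed invariant sets have regular vertices. Hence the relation $I\cap C_0(E^0)=C_0(V)$ is a lattice isomorphism between ideals $I$ and open sets $V$ with $d(r^{-1}(V))\subset V$ \cite[Theorems 3.19 and 7.6]{K3}. Each $E^0_U$ is such a set, because the $\rho_i$ are lax. By Lemma \ref{paths}, every such set is of this form, and $U$ is unique by Proposition \ref{P} (i). This proves the first claim.

Let $V=E^0_U$. The hereditary subalgebra generated by $C_0(V)$ is full in $\cO(E)(U)$. It is the algebra of the subgraph $(V,r^{-1}(V),d,r)$ \cite[Propositions 5.5 and 5.9]{K2}, which is again a Toeplitz algebra. So the inclusion $C_0(V)\to\cO(E)(U)$ is a $KK$-equivalence (\cite[Theorem 4.4]{P}, \cite[Section 6]{K1}). By Proposition \ref{DM} (ii), $\cO(E)$ is $\fE(X)$-equivalent to $C_0(E^0)$. In the extension
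$$0\to C_0(E^0)\to C_0(Q)\to C_0(W\times\R)\to0$$
the middle term is contractible over $X$. Thus $C_0(E^0)$ is equivalent to $C_0(W\times\R^2)$, and so to $C_0(W)$.
\end{proof}

\begin{lemma}\label{spi}
The algebra $B=\cO(E)$ is strongly purely infinite.
\end{lemma}

\begin{proof}
By \cite[Definition 5.1]{KR1}, it suffices to find $d_1,d_2\in B$ such that $d_i^*bd_j$ is as close as we wish to $\delta_{ij}b$, for all $b$ in a given finite set.

Let $\Theta\colon B\to C_0(E^0)$ be the compression of the Fock representation to its summand of degree zero. It is a conditional expectation vanishing on all $t^1(\mu)b$ and $b\,t^1(\mu)^*$. For $\xi\in C_d(E^1)$ supported on the copies with $k=0$, let $s_k(\xi)$ be the image under $t^1$ of its $k$-th copy. For every $b\in B$,
\begin{equation}\label{asym}
s_k(\xi)^*b\,s_l(\eta)-\delta_{kl}\langle\xi,\Theta(b)\eta\rangle\to0\qquad(k,l\to\infty).
\end{equation}
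Indeed, the difference is zero for $b\in C_0(E^0)$, and $s_k(\xi)^*t^1(\mu)\to0$ for each $\mu$.

Put $\psi_\xi(b)=\langle\xi,\Theta(b)\xi\rangle$. Let $\cC$ be the set of maps given by finite sums
$$\psi(b)=\sum_\nu\sum_{i,j}y_{\nu i}^*\,\psi_{\xi_\nu}(x_{\nu i}^*b\,x_{\nu j})\,y_{\nu j}\qquad(x_{\nu i},y_{\nu i}\in B).$$
Form two elements $d_1,d_2$ of the shape $\sum_{\nu,i}x_{\nu i}s_{k_\nu}(\xi_\nu)y_{\nu i}$, where all the indices $k_\nu$ used in the two are large and distinct. By \eqref{asym}, $d_i^*bd_j$ is close to $\delta_{ij}\psi(b)$. So it suffices to show that $\id_B$ lies in the point-norm closure of $\cC$.

The set $\cC$ is an operator convex cone, and $B$ is nuclear. By the separation theorem of E. Kirchberg and M. R\o rdam (\cite[Proposition 4.2]{KR2}, \cite[Theorem 2.5]{G1}), it is enough to show that each $b\geq0$ lies in the ideal $J$ generated by $\{\psi(b)\mid\psi\in\cC\}$.

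Let $J\cap C_0(E^0)=C_0(V)$, and put $f=\Theta(x^*bx)$ for $x\in B$. Since $\langle\xi,f\xi\rangle\in J$ for all $\xi$ as above, $f(r(e))>0$ implies $d(e)\in V$. If $f(v)>0$, then Lemma \ref{paths} gives a path of positive length from $v$ into $\{f>0\}$. Hence $v\in V$. Thus $f\in C_0(V)$. By polarization, $b$ lies in the ideal
$$I=\{c\in B\mid\Theta(xcy)\in C_0(V)\text{ for all }x,y\in B\}.$$
We have $I\cap C_0(E^0)\subset C_0(V)$, and so $I\subset J$ by Lemma \ref{ideals}.
\end{proof}

\begin{theorem}\label{real}
For every space $W$ over $X$, there is a topological graph without loops whose $C^*$-algebra is of Kirchberg type, has primitive ideal space $X$, and is $\fE(X)$-equivalent to $C_0(W)$. The graph is finite-dimensional if $W$ is.
\end{theorem}

\begin{proof}
Take the graph $E_\infty$ of \cite[Proposition 6.6]{K2}, whose algebra is $\cO(E)\otimes\K$. It has no loops, and its vertex space is $E^0\times\N$. A separable, nuclear, stable, strongly purely infinite algebra absorbs $\cO_\infty$ \cite[Theorem 8.6]{KR1}. So the claim follows from Lemmas \ref{ideals} and \ref{spi}.
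\end{proof}

\section{Spaces over $X$ from topological graphs}\label{SecBack}

In this section, we prove a converse for finite-dimensional graphs. If $\cO(E)$ is separable, then $E$ is second countable \cite[Section 6]{K1}. Moreover $\cO(E)\cong C^*(G(Z,\sigma))$, where $\sigma$ is the shift on the boundary path space $Z$ \cite{Y,KL}. The groupoid $G(Z,\sigma)$ is described in \cite[Section 10.3]{K2}. It is amenable, and its isotropy groups are subgroups of $\Z$. It is principal if $E$ has no loops.

If $E$ is finite-dimensional, then so is $Z$. Indeed, the infinite paths form the projective limit of the spaces $E^n$. The finite paths form a countable union of locally closed sets, each of which embeds in some $E^n$. So $Z$ is a union of two subspaces of dimension at most $\dim E^0$.

\begin{lemma}\label{separate}
Let $A=C^*_r(G)$ be of Kirchberg type with $\Prim A=X$, where $G$ is principal or $G=G(Z,\sigma)$. Then $G$ is amenable, and there is an invariant continuous map $\tau\colon G^0\to X$ with $A(U)=C^*(G|_{\tau^{-1}(U)})$ for all open $U$.
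\end{lemma}

\begin{proof}
Amenability follows from nuclearity \cite{AR}. We claim that for each closed invariant $C\subset G^0$, the interior of the isotropy of $G|_C$ is $C$. This is trivial if $G$ is principal. If it fails for $G(Z,\sigma)$, then some $\sigma^k$ with $k\geq1$ is the identity on a non-empty relatively open set $N\subset C$. The orbits of $G|_N$ are then finite, so $C^*(G|_N)$ has a non-zero finite-dimensional representation. But it is a hereditary subalgebra of a quotient of $A$, and hence absorbs $\cO_\infty$ \cite{TW}. This proves the claim.

By \cite[Corollary 4.9]{Re}, the map $V\mapsto C^*(G|_V)$ is now a lattice isomorphism from invariant open sets onto ideals. Sobriety of $X$ gives $\tau$.
\end{proof}

\begin{proposition}\label{back}
Let $A=\cO(E)$ be of Kirchberg type with $\Prim A=X$. If $E$ is finite-dimensional, then $A$ is $\fE(X)$-equivalent to $C_0(W)$ for a finite-dimensional space $W$ over $X$.
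\end{proposition}

\begin{proof}
Let $Y\subset Z$ be the domain of $\sigma$, with inclusion $\iota$. Then $A$ is the algebra of the graph $(Z,Y,\sigma,\iota)$, whose set of regular vertices is $Y$ \cite[Proposition 10.9]{K2}. Let $H=C_\sigma(Y)$, and let $\cT$ be the Toeplitz algebra. By Lemma \ref{separate}, $Z$ is a space over $X$ and the sets $Z_U$ are invariant. So the ideals $C_0(Z_U)\cT$ make $\cT$ an algebra over $X$.

Let $J$ be the kernel of $\cT\to A$. We recall the derivation of Pimsner's exact sequence (\cite{P}, \cite[Section 6]{K1}). The map $t^0\colon C_0(Z)\to\cT$ is a $KK$-equivalence. Its restriction to $C_0(Y)$ is the orthogonal sum of the map $C_0(Y)\to\cK(H)\to\cT$ and an isomorphism onto a full hereditary subalgebra of $J$. The same holds over each $U$. By Proposition \ref{DM} (ii), we get an exact triangle
$$C_0(Y)\xrightarrow{\ \iota_*-\sigma_!\ }C_0(Z)\longrightarrow A$$
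in $\fE(X)$. Here $\sigma_!$ is the map $C_0(Y)\to\cK(H)\subset\cK(H\oplus C_0(Z))$, followed by the inverse of the inclusion of the full corner $C_0(Z)$. On an open set where $\sigma$ is injective, $\sigma_!$ is the class of the open embedding $\sigma$.

We now use the classical description of the transfer by tubular neighborhoods. Choose a topological embedding $j$ of $Y$ into the unit ball of $\R^n$, with $n$ odd. Since $\sigma$ is locally injective, the distance from $j(y)$ to the images of the other points in the fiber of $y$ is locally bounded away from zero. So there is a continuous $\e\colon Y\to(0,1]$ such that, in each fiber of $\sigma$, the open balls of radius $\e(y)$ about the points $j(y)$ are disjoint. The maps
$$g_t(y,v)=\Big(y,\ tj(y)+\frac{1-t+t\e(y)}{1+t|v|}\,v\Big)\qquad(0\leq t\leq1)$$
form an isotopy of open embeddings of $Y\times\R^n$ into itself, with $g_0=\id$. The map $\sigma\times\id$ is injective on the image of $g_1$. Hence $e_1=(\sigma\times\id)\circ g_1$ is an open embedding $Y\times\R^n\to Z\times\R^n$ over $X$ which represents the $n$-th suspension of $\sigma_!$.

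Let $e_0$ be the product of $\iota$ with an orientation reversing diffeomorphism of $\R^n$ onto a ball outside $\{|v|\leq2\}$. The images of $e_0$ and $e_1$ are disjoint. So $e_{0*}+e_{1*}$ is a $*$-homomorphism over $X$, and it represents the $n$-th suspension of $\sigma_!-\iota_*$. Its mapping cone is commutative and has finite-dimensional spectrum. It is equivalent to the $(n+1)$-st suspension of $A$, and hence to $A$.
\end{proof}

\section{Spaces over $X$ from cosheaves}\label{SecCosheaf}

In this section, we realize cosheaves of spectra by spaces over $X$, up to $K$-theory. We first check that this determines the $\fE(X)$-class. For finite $X$, the comparison of $E$-theory with diagrams of $KU$-modules is due to R. Bentmann \cite{Be}; see also \cite{Bu}.

\begin{lemma}\label{compare}
Let $A,B$ be separable nuclear $C^*$-algebras over $X$. If they are $\fE(X)$-equivalent, then $\bK_A\simeq\bK_B$. Conversely, if $\bK_A\simeq\bK_B$ on $\cL$ and all $A(U),B(U)$ satisfy the UCT, then $A$ and $B$ are $\fE(X)$-equivalent.
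\end{lemma}

\begin{proof}
By the universal property, $A\mapsto\bK_A$ gives a functor from $\fE(X)$ to the homotopy category of diagrams of $KU$-modules. This proves the first claim. In the same way we get maps
$$\fE(X_m;A,B)\to[\bK_A|_{\cL_m},\bK_B|_{\cL_m}],$$
compatible with restriction in $m$. If $A$ is $\C$ over a point with smallest neighborhood $J$, this map is the identity of $K_0(B(J))$. The functor preserves exact triangles and countable sums. So the map is bijective under our hypothesis, by Proposition \ref{DM} (iii).

By Proposition \ref{DM} (i), some element of $\fE(X;A,B)$ induces the given equivalence on each $\cL_m$. By continuity it gives isomorphisms $K_*(A(U))\cong K_*(B(U))$ for all $U$. It is invertible by the UCT and Proposition \ref{DM} (ii).
\end{proof}

By a {\em diagram} we now mean a functor from $\cL$ to spectra. For non-empty $J\in\cL$, let $S_J$ be the diagram with $S_J(U)=S$ if $J\subset U$, and $S_J(U)=0$ otherwise. Then $[\Sigma^iS_J,F]=\pi_iF(J)$. We call $\Sigma^iS_J$ a {\em cell} of degree $i$ and label $J$. A {\em finite diagram} is one built by attaching finitely many cells. An open set $O$ is {\em $m$-small} if it has a point $x$ such that $O\ll U$ whenever $x\in U\in\cL_m$.

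\begin{definition}
A sequence $D_1\to D_2\to\cdots$ of finite diagrams is {\em refining} if there are $m_1<m_2<\cdots$ such that the labels of $D_n$ lie in $\cL_{m_n}$ and those of $D_{n+1}$ are $m_n$-small.
\end{definition}

\begin{lemma}\label{refine}
Let $F$ be a cosheaf of spectra with all $KU_*F(U)$ countable. There is a refining sequence with a map $\colim D_n\to F|_\cL$ which is an isomorphism on $KU$-homology. If $F$ is bounded, the degrees of all the cells can be taken in one finite interval.
\end{lemma}

\begin{proof}
Fix $m$. For $U\in\cL$, let $U^\circ$ be the largest member of $\cL_m$ inside $U$, and put $F_m(U)=F(U^\circ)$. The map $F_m\to F$ is an equivalence on $\cL_m$. For $J\in\cL_m$, let $J^-$ be the union of the members of $\cL_m$ properly contained in $J$. Let $\cJ=\{J_1,\ldots,J_l\}$ consist of those $J$ with $J\neq J^-$, listed so that smaller sets come first.

Filter $F_m$ by the diagrams $U\mapsto F(U^\circ\cap(J_1\cup\cdots\cup J_i))$. We have $J_i\cap(J_1\cup\cdots\cup J_{i-1})=J_i^-$. So by the pushout property, the $i$-th quotient is
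$$\big(F(J_i)/F(J_i^-)\big)\wedge S_{J_i}.$$
Thus $F_m$ is built from cells with labels in $\cJ$, and it is the directed colimit of its finite subdiagrams. If $F$ is bounded with constant $c$, then $F(J)/F(J^-)$ has no homotopy below degree $-c$ and no homology above degree $c+1$. In this case we only need cells of degrees in $[-c,c+2]$.

Choose $x_J\in J\setminus J^-$ for $J\in\cJ$. Then $J$ is the smallest member of $\cL_m$ containing $x_J$. Consider the order preserving maps $\theta\colon\cJ\to\cL$ with $x_J\in\theta(J)\ll J$. Each $\theta(J)$ is $m$-small. These maps form a directed set with $\bigcup_\theta\theta(J)=J$, so $F|_\cJ=\colim_\theta F\circ\theta$.

Let $D$ be a finite diagram with labels in $\cJ$, and let $D^\theta$ be the left Kan extension of $D|_\cJ$ along $\theta$. It has the same cells as $D$, with each label $J$ replaced by $\theta(J)$. Maps $D^\theta\to F$ are the same as maps $D|_\cJ\to F\circ\theta$. Since $D$ is finite, each map $D\to F$ factors through the canonical map $D\to D^\theta$ for some $\theta$.

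Start with $D_1=0$, and suppose that $D_n\to F$ is given. Take $m=m_n>m_{n-1}$ such that $\cL_m$ contains the labels of $D_n$. The map factors through $F_m$, and hence through a finite subdiagram $D$. By enlarging $m$ and $D$, we can arrange that finitely many prescribed elements of the groups $KU_*F(U)$ with $U\in\cL$ come from $D$. We can also arrange that finitely many prescribed elements of the kernels of $KU_*D_n(U)\to KU_*F(U)$ vanish in $D$. Put $D_{n+1}=D^\theta$ as above. There are only countably many such requirements in all, so we can meet each of them at some stage.
\end{proof}

A {\em labeled complex} $R$ is built from a base point by attaching finitely many cells, each with a non-empty label in $\cL$. Writing $R^J$ for the union of the base point and the cells whose label contains $J$, we require that a cell with label $J$ is attached to $R^J$. A pointed map $R'\to R$ is {\em labeled} if it sends $R'^J$ into $R^J$ for all $J$.

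The union $R(U)$ of the open cells with label contained in $U$ is open in $R$. The diagram $\Pi_R(U)=\Pi(R(U))$ is contravariant for labeled maps. It has a cell of degree $-i$ and label $J$ for each $i$-cell of $R$ with label $J$. Call an interval of integers {\em stable} if it is contained in $[-2N+2,-N]$ for some $N\geq2$.

\begin{lemma}\label{Freud}
A finite diagram whose degrees lie in a stable interval is equivalent to $\Pi_R$ for a labeled complex $R$ with corresponding cells. If the degrees of $\Pi_R$ and $\Pi_{R'}$ lie in one stable interval, then every map $\Pi_R\to\Pi_{R'}$ comes from a labeled map $R'\to R$.
\end{lemma}

\begin{proof}
Consider the natural map $\colim_i[\Sigma^iR',\Sigma^iR]\to[\Pi_R,\Pi_{R'}]$, with labeled homotopy classes on the left. Suppose that $R$ and $R'$ are spheres with labels $J$ and $J'$. Then both sides are the same stable stem if $J'\subset J$, and are zero otherwise. By induction on cells and the five lemma, the map is always bijective.

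If the cells have dimensions in $[N,2N-2]$, then each $R^J$ is $(N-1)$-connected. By Freudenthal's theorem, $\pi_i(R^J)$ is stable for $i\leq2N-2$. Induction on the cells of $R'$ gives the second claim. The first follows by induction as well. A finite diagram is the fiber of a map $\Pi_R\to\Sigma^{1-i}S_J$, where $R$ has one cell fewer. This map comes from $\pi_{i-1}(R^J)$, and we attach a cell along a representative.
\end{proof}

\begin{lemma}\label{limit}
Let $R_1\leftarrow R_2\leftarrow\cdots$ be labeled maps such that $(\Pi_{R_n})$ is refining. Then $W=(\varprojlim R_n)\setminus\{*\}$ is a space over $X$ with $\Pi_W|_\cL\simeq\colim\Pi_{R_n}$.
\end{lemma}

\begin{proof}
Let $w\in W$. For large $n$, its $n$-th coordinate lies in an open cell, say with label $J_n$. We have $J_{n+1}\subset J_n$, and so $J_{n+1}\ll J_n$ by smallness. By Lemma \ref{point}, the $J_n$ form a neighborhood base of a point $\tau(w)$. Then $W_U$ is the increasing union of the inverse images of the open sets $R_n(U)$. Hence $\tau$ is continuous and $C_0(W_U)=\varinjlim C_0(R_n(U))$.
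\end{proof}

\begin{proposition}\label{cosheaf}
Let $F$ be a cosheaf of spectra on $X$ with all $KU_*F(U)$ countable. Assume one of the following.
\benu
\item $F$ is bounded.
\item $X$ is finite, and all $KU_iF(U)$ are finitely generated.
\item All $KU_iF(U)$ are torsion groups.
\eenu
Then there is a space $W$ over $X$ with $\bK_{C_0(W)}\simeq KU\wedge F$ on $\cL$. In the first two cases, we can take $\dim W<\infty$.
\end{proposition}

\begin{proof}
(i) Take $(D_n)$ from Lemma \ref{refine}. After one large even desuspension, all degrees lie in a fixed stable interval. Apply Lemmas \ref{Freud} and \ref{limit} and Bott periodicity. The $R_n$ have bounded dimension, so $\dim W<\infty$.

(ii) We reduce to (i). Let $L$ be the localization of spectra at $KU$. We use three results of A. K. Bousfield \cite[Section 4]{Bo}: we have $LY=LS\wedge Y$ for all $Y$; the spectrum $LS$ lies in the thick ideal generated by $KU$; and the kernel of $L$ is generated by finite spectra, namely the cofibers of the Adams maps.

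Since $X$ is finite, the cosheaves on $X$ are the diagrams on the finite ordered set $\cJ$ of smallest neighborhoods. The cosheaf $KU\wedge F$ is compact among cosheaves of $KU$-modules. The spectra $Y$ for which $F'\mapsto[F,Y\wedge F']_*$ preserves sums form a thick ideal. It contains $KU$, and hence $LS$. So $LF$ is compact among local cosheaves.

By the localization theorem \cite[Theorem 2.1]{N}, $LF$ is the image of an idempotent $e$ on $LD$ for a compact cosheaf $D$. By the same theorem $e=Lf\circ(Ls)^{-1}$, where $s,f\colon D'\to D$ are maps from a compact cosheaf and $Ls$ is invertible. Let $F'$ be the cofiber of
$$s-\mathrm{shift}\circ f\colon\bigvee_\N D'\to\bigvee_\N D.$$
Then $LF'$ is the telescope of $e$, which is $LF$. So $KU\wedge F'\simeq KU\wedge F$. The values of $D$ and $D'$ are finite spectra, and hence $F'$ is bounded.

(iii) Here $F$ is rationally trivial. Let $M_n=S/(n+1)!$, with maps $M_n\to M_{n+1}$ whose colimit is the Moore spectrum of $\Q/\Z$. With $(D_n)$ as in Lemma \ref{refine}, the diagram $\colim D_n\wedge M_n$ is $KU$-equivalent to $\Sigma F$.

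Each $M_n$ has a self-map $v_n\colon M_n\to\Sigma^{-q_n}M_n$, with $q_n>0$ even, which is a $KU$-equivalence. Suitable powers of $v_n$ and $v_{n+1}$ of the same degree commute with $M_n\to M_{n+1}$ up to homotopy. These are the existence and naturality of $v_1$-self-maps \cite{Ad,HS}, applied at each prime.

Choose $N_1<N_2<\cdots$ such that $N_n$ is divisible by $q_n$ and $q_{n+1}$, and the powers of degree $N_n$ commute in this way. Put $D'_n=\Sigma^{-N_n}D_n\wedge M_n$. Define $D'_n\to D'_{n+1}$ as the map $D'_n\to\Sigma^{-N_n}D_{n+1}\wedge M_{n+1}$, followed by $(N_{n+1}-N_n)/q_{n+1}$ copies of $v_{n+1}$. The maps $v_n^{N_n/q_n}$ give a $KU$-equivalence from $\colim D_n\wedge M_n$ to $\colim D'_n$.

For each single factor of $D'_n\to D'_{n+1}$, the degrees of its source and target lie in an interval whose length depends only on $D_n$, $D_{n+1}$ and $q_{n+1}$. If $N_n$ is large, all these intervals are stable. So Lemma \ref{Freud} realizes each factor by a labeled map. The diagram $D'_n$ has the labels of $D_n$, and Lemma \ref{limit} gives a space $W'$ with $KU\wedge\Pi_{W'}\simeq KU\wedge\Sigma F$ on $\cL$. Take $W=W'\times\R$.
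\end{proof}

\section{Spherical models of groupoid algebras}\label{SecGroupoid}

In this section, we show that a spherical model is necessary, with no assumption on dimension. We use an assembly map in the style of J. F. Davis and W. L\"uck \cite{DL}. For ample groupoids, a related spectrum was studied by X. Li \cite{Li}.

We need the following form of J.-L. Tu's theorem (\cite{Tu}, with \cite{BP,PY}). If $G$ is amenable with torsion-free isotropy groups, then $KK^G$ is generated, as a localizing subcategory, by the algebras $\Gamma_0(G;s^*C)$ induced from separable $C_0(G^0)$-algebras $C$. Here $s,r$ are the source and range maps of $G$, which acts by left translation. We also use that $KK^G$ is the universal split-exact, stable homotopy functor (see \cite[Section 1]{BP}).

\begin{proposition}\label{groupoid}
Let $G$ be amenable with torsion-free isotropy groups, and let $\tau\colon G^0\to X$ be continuous and invariant. Regard $A=C^*(G)$ as an algebra over $X$ by $A(U)=C^*(G|_{\tau^{-1}(U)})$. Then $A$ has a spherical model, and every $A(U)$ satisfies the UCT.
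\end{proposition}

\begin{proof}
The UCT is proved in \cite{Tu}. Let $\cC$ be the category whose objects are the open sets $V\subset G^0$, and whose morphisms $V\to V'$ are the open bisections $\gamma$ with $s(\gamma)=V$ and $r(\gamma)\subset V'$. A separable $G$-algebra $B$ gives a functor $V\mapsto B(V)$ from $\cC$ to $C^*$-algebras.

Let $H_V$ be the closed right ideal of $B\rtimes G$ generated by $B(V)$. Left translation by $\gamma$ is an isometric module map $H_V\to H_{V'}$. So $V\mapsto\cK(H_V\oplus(B\rtimes G))$ is also a functor on $\cC$. We have natural $*$-homomorphisms
$$B(V)\longrightarrow\cK(H_V\oplus(B\rtimes G))\longleftarrow B\rtimes G.$$
The functor on the right is constant, and its image is a full corner. Thus we get a map of $KU$-modules, natural in $B$,
$$\alpha_B\colon\colim_{V\in\cC}\bK(B(V))\to\bK(B\rtimes G).$$
Both sides are homotopy invariant, stable and exact in $B$, and preserve sums. So the $B$ for which $\alpha_B$ is an equivalence form a localizing subcategory of $KK^G$.

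Let $B=\Gamma_0(G;s^*C)$. Then $B(V)=\Gamma_0(r^{-1}(V);s^*C)$. By the cosheaf property, $\bK(B(V))$ is the colimit of $\bK(C(s(\gamma)))$ over the open bisections $\gamma\subset r^{-1}(V)$. So the source of $\alpha_B$ is the colimit of $\bK(C(s(\gamma)))$ over the category of such pairs $(V,\gamma)$. A morphism $(V,\gamma)\to(V',\gamma')$ is a morphism $\delta\colon V\to V'$ with $\delta\gamma\subset\gamma'$.

The functor $(V,\gamma)\mapsto s(\gamma)$ to the ordered set of open subsets of $G^0$ has the left adjoint $V\mapsto(V,V)$. It is therefore cofinal. So the colimit is $\bK(C)$, the value at $(G^0,G^0)$. Under this identification, $\alpha_B$ is induced by the embedding $C\to B\rtimes G$ as sections supported on $G^0$. This is a full corner. Hence $\alpha_B$ is an equivalence for induced $B$, and so for all $B$.

Applying this to $B=C_0(\tau^{-1}(U))$, we see that
$$F(U)=\colim_{V\in\cC}\Pi(V\cap\tau^{-1}(U))$$
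satisfies $KU\wedge F\simeq\bK_A$. It is a colimit of cosheaves, and hence a cosheaf.
\end{proof}

\section{The characterization}\label{SecMain}

We now combine the preceding sections.

\begin{theorem}\label{MainA}
For a $C^*$-algebra $A$ of Kirchberg type with $X=\Prim A$, the following are equivalent.
\benu
\item $A\cong\cO(E)$ for a finite-dimensional topological graph $E$.
\item $A$ is $\fE(X)$-equivalent to $C_0(W)$ for a finite-dimensional space $W$ over $X$.
\item All ideals of $A$ satisfy the UCT, and $A$ has a bounded spherical model.
\eenu
In this case $E$ can be chosen without loops.
\end{theorem}

\begin{proof}
Proposition \ref{back} gives (i)$\Rightarrow$(ii). Theorems \ref{real} and \ref{class} give (ii)$\Rightarrow$(i), with no loops. Under (ii), each $A(U)$ is $KK$-equivalent to $C_0(W_U)$, and $\Pi_W$ is a bounded spherical model of $A$ by Lemma \ref{compare}. Finally, (iii)$\Rightarrow$(ii) follows from Proposition \ref{cosheaf} (i) and Lemma \ref{compare}.
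\end{proof}

\begin{theorem}\label{MainB}
For a $C^*$-algebra $A$ of Kirchberg type with $X=\Prim A$, consider the following conditions.
\benu
\item $A$ is $\fE(X)$-equivalent to $C_0(W)$ for a space $W$ over $X$.
\item $A\cong\cO(E)$ for a topological graph $E$.
\item $A\cong C^*_r(G)$ for a principal \'etale groupoid $G$.
\item All ideals of $A$ satisfy the UCT, and $A$ has a spherical model.
\eenu
Then {\rm(i)} implies {\rm(ii)} and {\rm(iii)}, and each of these implies {\rm(iv)}. All four are equivalent if $A$ has finitely many ideals, all with finitely generated $K$-groups. They are also equivalent if all ideals of $A$ have torsion $K$-groups.
\end{theorem}

\begin{proof}
Under (i), Theorems \ref{real} and \ref{class} give a graph without loops, and its groupoid is principal. By Lemma \ref{separate} and Proposition \ref{groupoid}, each of (ii) and (iii) implies (iv). In the two special cases, (iv)$\Rightarrow$(i) follows from Proposition \ref{cosheaf} and Lemma \ref{compare}.
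\end{proof}

\begin{remark}
Outside these two cases, we have not characterized the algebras of infinite-dimensional graphs. Nor do we treat non-stable algebras.
\end{remark}

\section{Examples 1}\label{SecEx1}

In this section, we decide the condition for a family of algebras $A$ of Kirchberg type with exactly one non-trivial ideal $I$, where $I$ and $A$ satisfy the UCT. In \cite{Ro}, M. R\o rdam showed that such extensions are classified by their six-term exact sequences, and that every six-term exact sequence of countable abelian groups occurs. (The extensions absorb $\cO_\infty$ by \cite{TW}.)

Fix an odd integer $n\geq3$. Call a six-term exact sequence {\em uniform} if its groups are free $\Z/n^2$-modules of finite rank, and each map $M\to M'$ has kernel $nM$ and image $nM'$. Each map then induces an isomorphism $M/nM\to nM'\cong M'/nM'$. The composite of these six isomorphisms is an automorphism $\mu$ of $K_0(I)/n$, which we call the {\em monodromy}.

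We can choose bases in which the first five maps are multiplication by $n$ and the last is $n\mu$. So uniform sequences of rank $k$ are classified by the conjugacy classes in $GL_k(\Z/n)$. The sign convention for the boundary maps affects only the sign of $\mu$, and plays no role below.

\begin{definition}
For $k\geq1$, let $A_{n,k}$ be the algebra whose sequence is uniform of rank $k$, with monodromy the cyclic permutation of $k$ basis vectors.
\end{definition}

\begin{lemma}
The algebra $A_{n,k}$ is isomorphic to its opposite if and only if $k$ is even.
\end{lemma}

\begin{proof}
Identify the $K$-groups of an algebra and of its opposite by transposition. The exponential map is unchanged. The index map changes sign, because $v^*v$ and $vv^*$ are exchanged. So the opposite algebra has monodromy $-\mu$. If $k$ is odd, then $(-\mu)^k=-1\neq\mu^k$. If $k$ is even, the diagonal matrix with entries $(-1)^j$ conjugates $\mu$ to $-\mu$.
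\end{proof}

We index the Bernoulli numbers so that $B_2=1/6$ and $B_4=-1/30$.

\begin{theorem}\label{MainC}
The following are equivalent.
\benu
\item $A_{n,k}$ is the $C^*$-algebra of a topological graph.
\item $A_{n,k}$ is the $C^*$-algebra of a principal \'etale groupoid.
\item $a^k\equiv1\pmod n$ for every integer $a$ prime to $n$.
\item $k$ is even, and $n$ divides the denominator of $B_k/2k$.
\eenu
\end{theorem}

\begin{proof}
Theorem \ref{MainB} gives (i)$\Leftrightarrow$(ii). Both (iii) and (iv) say that $(p-1)p^{e-1}$ divides $k$ for each prime power $p^e>1$ dividing $n$; for (iv) this is von Staudt's theorem.

(i)$\Rightarrow$(iii). A spherical model gives a cofiber sequence of spectra whose $KU$-homology is the six-term sequence. Let $a>0$ be prime to $n$. Inverting $a$ does not change these groups. So the stable Adams operation $\psi^a$ of $KU[1/a]$ acts on them by automorphisms, commuting with the maps of the long exact sequence. For the Bott element $\beta$ we have $\psi^a(\beta x)=a\beta\psi^a(x)$. Six maps of the long exact sequence lower the degree by two, so $\mu$ involves one multiplication by $\beta$. Hence $\psi^a\mu=a\mu\psi^a$. Since $\mu^k=1$, we get $a^k\equiv1\pmod n$.

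(iv)$\Rightarrow$(i). By J. F. Adams \cite{Ad}, the stable stem $\pi_{2k-1}(S)$ has an element of order $n$ whose complex $e$-invariant has order $n$. It lifts to $\pi_{2k}(S/n)$. As $n$ is odd, this group is killed by $n$, so the lift extends to a map $v\colon\Sigma^{2k}S/n\to S/n$. On $KU$-homology, $v$ is multiplication by $\pm n$ times the $e$-invariant, which is a unit. So $v$ becomes invertible after the localization $L$ at $KU$.

Put $M_j=L\Sigma^jS/n^2$, and let $y_j\in KU_j(M_j)$ be the class of the bottom cell. Define
$$f\colon\bigvee_{j=0}^{2k-1}M_j\longrightarrow\bigvee_{j=1}^{2k}M_j$$
to have the following components: the Bockstein maps $M_j\to M_{j+1}$ for $0\leq j<2k$; multiplication by $n$ on $M_j$ for $0<j<2k$; and
$$M_0\to LS/n\xrightarrow{\ \lambda v^{-1}\ }L\Sigma^{2k}S/n\to M_{2k}.$$
Here $\lambda$ is a unit modulo $n$, and the outer maps induce the surjection $\Z/n^2\to\Z/n$ and the injection $\Z/n\to\Z/n^2$. The Bockstein maps vanish on $KU$-homology by parity. So $f_*$ is $n$ times an isomorphism.

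Let $C$ be the cofiber of $f$. The class $ny_j\in\ker f_*$ is the restriction to the bottom cell of a map $i\colon\Sigma^jS/n\to M_j$ which has degree one on the top cell. After smashing with $KU$, the map $f\circ i$ factors through the top cell. There its Bockstein component is $y_{j+1}$, and its other component is zero by parity. Hence $ny_j$ has a lift $z_j\in KU_{j+1}(C)$ such that $nz_j$ is, up to sign, the image of $y_{j+1}$.

Each group $KU_i(C)$ has order $n^{2k}$. We have just seen that it is generated by Bott translates of $k$ of the $z_j$, which are killed by $n^2$. So it is free over $\Z/n^2$, and the sequence is uniform. Three consecutive maps send $y_j$ to $\pm y_{j-1}$ modulo $n$ for $j>0$, and send $y_0$ to $\lambda$ times a fixed unit times a Bott translate of $y_{2k-1}$. Thus the monodromy permutes $k$ basis vectors cyclically up to units, and we can choose $\lambda$ so that its $k$-th power is $1$. Then the sequence is that of $A_{n,k}$.

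The map $f$ is a cosheaf on the two-point space $\Prim A_{n,k}$. By Proposition \ref{cosheaf} (ii) and Theorem \ref{real}, there is a topological graph algebra of Kirchberg type with one non-trivial ideal and this six-term sequence. It and its ideal satisfy the UCT. By \cite{Ro}, it is isomorphic to $A_{n,k}$.
\end{proof}

The denominators for $k=2,4,6$ are $24$, $240$ and $504$. For instance, $A_{3,2}$ and $A_{5,4}$ are topological graph algebras. The algebra $A_{5,2}$ is isomorphic to its opposite, and its ideal and its quotient are topological graph algebras. Yet it comes neither from a topological graph nor from a principal \'etale groupoid.

\section{Examples 2}\label{SecEx2}

Theorem \ref{MainA} also has positive consequences. For every non-zero separable nuclear $C^*$-algebra $B$, the algebra $B\otimes\cO_2\otimes\K$ has the spherical model $F=0$, so it comes from a finite-dimensional topological graph. The next result shows that, after tensoring with $\cO_\infty\otimes\K$, a single topological correspondence can replace the action of a large group. It applies to $\Z^k$, to free groups and to torsion-free hyperbolic groups, and it needs no minimality.

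\begin{proposition}
Let $\Gamma$ be a countable group of finite homological dimension over $\Z$. Suppose that $\Gamma$ acts freely and amenably on a non-empty, finite-dimensional, second countable, locally compact Hausdorff space $Z$. Then $(C_0(Z)\rtimes\Gamma)\otimes\cO_\infty\otimes\K$ is the $C^*$-algebra of a finite-dimensional topological graph.
\end{proposition}

\begin{proof}
The ideals correspond to invariant open sets \cite{Re}, and they satisfy the UCT \cite{Tu}. So $Z$ is a space over the primitive ideal space. In the proof of Proposition \ref{groupoid} for the transformation groupoid, replace $\cC$ by its subcategory with the single object $Z$ and morphisms $\Gamma$. For an induced algebra $B=\bigoplus_\Gamma C$, the colimit is again $\bK(C)$, so the rest of that proof applies. Hence the homotopy orbits $F(U)=\Pi(Z_U)_{h\Gamma}$ form a spherical model. They have no homotopy below degree $-\dim Z$, and no homology above the homological dimension of $\Gamma$. Now apply Theorem \ref{MainA}.
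\end{proof}

\end{document}
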